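\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\title{Determinants of conformal sub-Laplacians on CR three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defn}[lem]{\it Definition}
\newtheorem{rem}[lem]{\it Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calI}{\mathcal{I}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\th}{\theta}
\newcommand{\pa}{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\ep}{\epsilon}

\begin{document}
\maketitle

\begin{abstract}
We prove an explicit Polyakov formula for the determinant of the conformal sub-Laplacian on a closed strictly pseudoconvex CR 3-manifold. We use it to solve the extremal problem for this determinant on the CR 3-sphere: over all contact forms the minimum is $2^{1/24}$, and it is attained only by the standard form, up to automorphisms and constant factors. This is the CR counterpart of the theorems of Onofri and of Branson, Chang and Yang. The formula and the characterization of the minimizers hold for the whole Folland--Stein family of covariant sub-Laplacians with parameter in $(-1,1)$. We also bound the determinant from below on embeddable manifolds and determine the case of equality.
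\end{abstract}

\section{Introduction}
In 1981 Polyakov \cite{Pol} computed how the determinant of the Laplacian on a surface changes with the conformal factor. His formula and Onofri's inequality \cite{On} show that the round metric on $S^2$ has the largest determinant among metrics of the same area; see also \cite{OPS}. Branson and \O rsted \cite{BO} found the corresponding formula for the conformal Laplacian in dimension four. The extremal problem was then solved on $S^4$ by Branson, Chang and Yang \cite{BCY}, and on $S^6$ by Branson \cite{Br}.

In CR geometry the role of the conformal Laplacian is played by the conformal sub-Laplacian of Jerison and Lee \cite{JL1}. In dimension three this is
$$
L_\th=\Delta_b+\tfrac14R,
$$
where $\th$ is a contact form and $R$ is its Tanaka--Webster scalar curvature. One is led to ask whether the standard contact form $\th_0$ on the sphere is extremal for $\det L_\th$. Much of the surrounding theory is in place. Stanton \cite{St} studied the heat invariants of $L_\th$. Branson, Fontana and Morpurgo \cite{BFM}, with determinants among their motivations, proved a sharp CR version of the Beckner--Onofri inequality for CR pluriharmonic conformal factors. To our knowledge, however, neither an explicit Polyakov formula nor an extremal theorem for $\det L_\th$ has been obtained.

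We give both in dimension three. Let $A$ be the torsion of $\th$ and let $dV=\th\wedge d\th$. We show in Theorem \ref{polyakov} that, if $L_\th$ is invertible, then
\begin{equation}\label{intro-pol}
\log\det L_\th=\calD(M)+\alpha\int_MR^2\,dV+\beta\int_M(R^2-4|A|^2)\,dV,
\end{equation}
where $\calD(M)$ does not depend on $\th$ and
\begin{equation}\label{intro-const}
\alpha=\frac{2\pi^2\log2-9\zeta(3)}{512\pi^4},\qquad
\beta=\frac{63\zeta(3)-10\pi^2\log2}{1536\pi^4}.
\end{equation}
In contrast with the Riemannian formulas, the whole dependence on $\th$ is through integrals of local invariants, and no volume normalization is needed. Both constants are positive.

On $S^3$ with $\th=e^u\th_0$, formula \eqref{intro-pol} can be rewritten as
$$
\log\frac{\det L_\th}{\det L_{\th_0}}
=4\alpha\int_{S^3}|A|^2dV+3(\alpha+\beta)\int_{S^3}u\,P_0u\,dV_0,
$$
where $P_0\ge0$ is the CR Paneitz operator of $\th_0$. It follows (Theorem \ref{sphere}) that
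$$
\det L_\th\ge2^{1/24}
$$
for every contact form $\th$, with equality exactly for the constant multiples of the pullbacks of $\th_0$ by CR automorphisms. Here $u$ is arbitrary and need not be pluriharmonic. The same argument identifies the minimizers on any manifold that carries a torsion-free form of constant curvature and on which the operator is invertible (Theorem \ref{einstein}). For a general embeddable manifold, a theorem of Takeuchi turns \eqref{intro-pol} into a lower bound in terms of $\calD(M)$, the CR Yamabe constant and the total $Q$-prime curvature (Theorem \ref{embeddable}).

The operator $L_\th$ is the member $\nu=0$ of a family of covariant operators $L_{\th,\nu}$, $-1<\nu<1$, modelled on the operators $\Delta_b-i\nu T$ of Folland and Stein \cite{FS}. We treat the whole family at once. The constants then become functions of $\nu$, and the main step is to represent them as integrals of positive functions (Theorem \ref{a2thm}).

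Our results concern dimension three only. We do not settle the extremal problem on $S^{2n+1}$ for $n\ge2$.

Here is the plan. In \S2 we introduce the operators and two curvature integrals. In \S3 we reduce the variation of the determinant to one heat invariant, which we compute in \S4. The Polyakov formula and the extremal theorems are proved in \S5. The appendix, \S6, derives the closed forms \eqref{intro-const}.

\begin{rem}\rm
Determinants of other operators on CR 3-manifolds have been studied by Rumin and Seshadri \cite{RS}, for the Laplacians of the contact complex, and by Maalaoui \cite{Ma}, for the $P$-prime operator on pluriharmonic functions. The passage from determinants to heat invariants in \S3 is the method of Branson and \O rsted. From Hirachi \cite{H1,H2} we take the list of local invariants of the critical weight, and the device of finding universal constants by rescaling the flat contact form.
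\end{rem}

\medskip\noindent
{\em Notations.}
Throughout, $M$ is a closed connected strictly pseudoconvex CR 3-manifold. Contact forms are smooth and have positive Levi form. The symbol $\zeta$ without a subscript is the Riemann zeta function.

\section{Conformal sub-Laplacians}

\subsection{Pseudo-hermitian geometry}
Given $\th$, let $T,Z,\bar Z$ be a local frame whose dual coframe $\th,\th^1,\th^{\bar1}$ satisfies $d\th=i\th^1\wedge\th^{\bar1}$. The Tanaka--Webster connection form $\omega$ is imaginary, and $d\th^1\equiv\th^1\wedge\omega$ mod $\th$. The subscripts $0,1,\bar1$ denote covariant derivatives. We put $\Delta_bu=-u_{1\bar1}-u_{\bar11}$ and $|A|^2=|A_{11}|^2$.

For $\wh\th=e^u\th$ we use the frame $\wh Z=e^{-u/2}Z$. Then $\wh{dV}=e^{2u}dV$ and, by \cite{L},
\begin{equation}\label{trans}
\begin{aligned}
e^u\wh R&=R+2\Delta_bu-2|u_1|^2,\\
e^u\wh A_{11}&=A_{11}+iu_{11}-i(u_1)^2,\\
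\wh\omega&\equiv\omega+\tfrac32(u_1\th^1-u_{\bar1}\th^{\bar1})\mod\th.
\end{aligned}
\end{equation}
We normalize the $Q$-curvature and the CR Paneitz operator by
$$
Q=\tfrac23(\Delta_bR-2\Im A_{11,\bar1\bar1}),\qquad
Pu=4(u_{\bar111}+iA_{11}u_{\bar1})_{,\bar1}.
$$
The operator $P$ is real and symmetric \cite{GL}, and Hirachi \cite{H1} proved that
\begin{equation}\label{transQ}
e^{2u}\wh Q=Q+Pu.
\end{equation}
If $A=0$, then $P=(\Delta_b+iT)(\Delta_b-iT)$. The two factors commute and are nonnegative, so $P\ge0$ in this case.

Set
$$
\calI(\th)=\int_M(R^2-4|A|^2)\,dV.
$$
For pseudo-Einstein $\th$ this is a constant multiple of the total $Q$-prime curvature \cite{CY,H2}. The second part of the next lemma is due to Case and Yang \cite{CY}.

\begin{lem}\label{varlem}
{\rm (i)} Along $e^{\ep u}\th$ one has, at $\ep=0$,
$$
\frac d{d\ep}\int_MR^2dV=4\int_Mu\,\Delta_bR\,dV,\qquad
\frac{d\calI}{d\ep}=6\int_MuQ\,dV.
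$$
{\rm (ii)} $\displaystyle\calI(e^u\th)=\calI(\th)+3\int_M(uPu+2Qu)\,dV$.
\end{lem}

\begin{proof}
By \eqref{trans}, the derivatives of $R^2dV$ and $|A|^2dV$ are $4R\Delta_bu\,dV$ and $2\Re(iu_{11}A_{\bar1\bar1})\,dV$. The latter has the same integral as $2u\Im A_{11,\bar1\bar1}\,dV$. This gives (i). By (i) and \eqref{transQ}, the derivative of $\calI(e^{\ep u}\th)$ at a general $\ep$ is $6\int u(Q+\ep Pu)\,dV$. Integration over $[0,1]$ gives (ii).
\end{proof}

\subsection{The operators}
Fix $\nu\in(-1,1)$. If $\nu\ne0$, we assume that $T^{1,0}M$ is trivial and fix a homotopy class of global frames $Z$. No such assumption is made for $\nu=0$. Let $D=d+\frac\nu3\omega$, a unitary connection on the trivial line bundle.

\begin{defn}
$L_{\th,\nu}$ is the self-adjoint operator on $L^2(dV)$ with quadratic form
$$
q_\th(f)=\int_M\Big((1+\nu)|D_Zf|^2+(1-\nu)|D_{\bar Z}f|^2+\frac{1-\nu^2}4R|f|^2\Big)dV.
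$$
\end{defn}

These are the CR invariant sub-Laplacians on densities (see \cite{GG}), written in a unitary trivialization. We have $L_{\th,0}=L_\th$. Replacing $Z$ by $e^{i\chi}Z$, with $\chi$ real, conjugates the operator by $e^{i\nu\chi/3}$. On $S^3$ all frames are related in this way, so the spectrum depends only on $\th$ and $\nu$.

\begin{lem}\label{cov}
The operator $L_{e^u\th,\nu}$ is unitarily equivalent to $e^{-u/2}L_{\th,\nu}\,e^{-u/2}$ through multiplication by $e^u$.
\end{lem}

\begin{proof}
We must show that $q_{e^u\th}(e^{-u/2}g)=q_\th(g)$. By \eqref{trans}, the left-hand side is the integral against $dV$ of
\begin{multline*}
(1+\nu)\Big|D_Zg-\frac{1-\nu}2u_1g\Big|^2
+(1-\nu)\Big|D_{\bar Z}g-\frac{1+\nu}2u_{\bar1}g\Big|^2\\
+\frac{1-\nu^2}4\big(R+2\Delta_bu-2|u_1|^2\big)|g|^2.
\end{multline*}
The terms in $|u_1|^2|g|^2$ cancel. The cross terms add up to $-(1-\nu^2)\Re\big(u_{\bar1}(|g|^2)_1\big)$. After integration by parts they cancel the term containing $\Delta_bu$.
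\end{proof}

\section{Heat invariants and the determinant}

\subsection{The heat expansion}
The principal part of $L_{\th,\nu}$ is $\Delta_b-i\nu T$. Since $|\nu|<1$, the heat parametrix of Beals, Greiner and Stanton \cite{BGS} applies; see also \cite{St} and \cite[Ch.~5]{Po}. We use the following consequences of that construction.

The operator $L_{\th,\nu}$ is bounded below and has discrete spectrum $\{\lambda_j\}$. Its heat kernel with respect to $dV$ satisfies
\begin{equation}\label{heat}
K(s,x,x)\sim\sum_{j\ge0}s^{j-2}a_j(x)\qquad(s\downarrow0).
\end{equation}
If $\th$ depends smoothly on a parameter, the expansion is locally uniform in the parameter and may be differentiated with respect to it. Each $a_j$ is local, and replacing $\th$ by $c\th$ multiplies it by $c^{-j}$. In the normal coordinates and radially parallel frame at $x$, the number $a_j(x)$ is a universal polynomial in the Taylor coefficients of the operator. These Taylor coefficients are polynomials in $R$, $A$ and their covariant derivatives \cite{JL3}.

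The diagonal of $K$ does not depend on the frame. Thus $a_2$ is a real scalar pseudo-hermitian invariant of weight $-2$. By \cite[Lem.~6.1]{H2}, every such invariant is a universal linear combination of $\Delta_bR$, $Q$, $TR$, $R^2$ and $|A|^2$. Hence
\begin{equation}\label{five}
a_2=c_1\Delta_bR+c_2Q+c_3\,TR+c_4R^2+c_5(R^2-4|A|^2),
\end{equation}
with real constants that depend only on $\nu$.

\subsection{Variation of the determinant}
Suppose that $L_{\th,\nu}$ is invertible. By Lemma \ref{cov} this condition is independent of $\th$. It holds if some contact form has $R>0$, and in particular on the standard sphere. By \eqref{heat}, the series
$$
\zeta_\th(\sigma)=\sum_j|\lambda_j|^{-\sigma},\qquad\Re\sigma>2,
$$
continues meromorphically to $\bC$. It is regular at $0$, where $\zeta_\th(0)=\int_Ma_2\,dV$.

\begin{defn}
$\det L_{\th,\nu}=\exp(-\zeta_\th'(0))$.
\end{defn}

If there are negative eigenvalues, this is the absolute value of the usual determinant.

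\begin{prop}\label{vardet}
Let $\th_\ep=e^{\ep u}\th$. Then $\zeta_{\th_\ep}(0)$ is independent of $\ep$, and
$$
\log\frac{\det L_{\th_1,\nu}}{\det L_{\th,\nu}}
=-\int_0^1\!\!\int_Mu\,a_2(\th_\ep)\,dV_\ep\,d\ep.
$$
\end{prop}

\begin{proof}
The operators $B_\ep=e^{-\ep u/2}L_{\th,\nu}e^{-\ep u/2}$ form an analytic self-adjoint family with compact resolvent, and $\dot B_\ep=-\frac12(uB_\ep+B_\ep u)$. Choose eigenvalues $\lambda_j$ and orthonormal eigenfunctions $f_j$ that are analytic in $\ep$. Then $\dot\lambda_j=-\lambda_j\langle uf_j,f_j\rangle$. For $\Re\sigma>2$ this gives
\begin{equation}\label{zetadiff}
\zeta_{\th_1}(\sigma)-\zeta_\th(\sigma)=\sigma\int_0^1F_\ep(\sigma)\,d\ep,
\qquad F_\ep(\sigma)=\sum_j\langle uf_j,f_j\rangle|\lambda_j|^{-\sigma}.
\end{equation}
Integrate \eqref{heat} against $u$ and take the Mellin transform, treating the finitely many negative eigenvalues separately. This continues $F_\ep$ meromorphically, uniformly in $\ep\in[0,1]$. The continuation is regular at $0$, with $F_\ep(0)=\int u\,a_2(\th_\ep)\,dV_\ep$. Both claims now follow from the Taylor expansion of \eqref{zetadiff} at $\sigma=0$.
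\end{proof}

\section{The critical heat invariant}

For $\tau\in\bC$ write $S=\sinh\tau$ and $C=\cosh\tau$. Put
\begin{equation}\label{series}
\begin{aligned}
\varphi(\tau)&=\tau^2+\tau SC-2S^2
=\sum_{k\ge3}\frac{k-2}2\,\frac{(2\tau)^{2k}}{(2k)!},\\
\psi(\tau)&=2\tau^2S^2+8S^2-7\tau SC-\tau^2
=\sum_{k\ge3}(k-2)^2\frac{(2\tau)^{2k}}{(2k)!}.
\end{aligned}
\end{equation}
The expansions follow from $2S^2=\cosh2\tau-1$ and $2SC=\sinh2\tau$. They show that the convergent integrals
\begin{equation}\label{const}
\begin{aligned}
\alpha_\nu&=\frac1{128\pi^2}\int_0^\infty\frac{\varphi(\tau)\cosh\nu\tau}{\tau^3\sinh^3\tau}\,d\tau,\\
\beta_\nu&=\frac1{384\pi^2}\int_0^\infty\frac{\psi(\tau)\cosh\nu\tau}{\tau^3\sinh^3\tau}\,d\tau
\end{aligned}
\end{equation}
are {\em positive} for all $\nu\in(-1,1)$.

\begin{thm}\label{a2thm}
The heat invariant $a_2$ of $L_{\th,\nu}$ is
$$
a_2=-4\alpha_\nu\Delta_bR-6\beta_\nu Q.
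$$
\end{thm}

The proof occupies the rest of this section. We linearize $a_2$ at the flat contact form in two ways, once from \eqref{five} and once from the heat equation.

\subsection{Linearization on the Heisenberg group}
On $\bH=\bC\times\bR$ take
$$
\th_\bH=dt+\tfrac i2(z\,d\bar z-\bar z\,dz),\qquad
Z=\pa_z+\tfrac i2\bar z\,\pa_t,\qquad T=\pa_t.
$$
Then $\omega$, $R$ and $A$ vanish, and the operator is $L=\Delta_b-i\nu T$. Let $\rho=|z|^2/2$. On functions of $(\rho,t)$ we have
$$
\Delta_b=-(\rho\pa_\rho^2+\pa_\rho+\rho\pa_t^2),\qquad dV=4\pi\,d\rho\,dt.
$$
Along $e^{\ep u}\th_\bH$, the derivatives of $\Delta_bR$, $Q$ and $TR$ at $\ep=0$ are $2\Delta_b^2u$, $(\Delta_b^2+T^2)u$ and $2T\Delta_bu$. For three choices of $u$ their values at the origin are
\begin{equation}\label{table}
\begin{array}{c|ccc}
u&\Delta_bR&Q&TR\\\hline
\rho^2&8&4&0\\
t^2&4&4&0\\
\rho t&0&0&-2
\end{array}
\end{equation}

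\begin{lem}\label{c45}
$c_4=c_5=0$.
\end{lem}

\begin{proof}
By Proposition \ref{vardet}, $\int a_2\,dV=c_4\int R^2dV+c_5\calI$ takes the same value for all contact forms on the standard sphere. Lemma \ref{varlem} then gives $4c_4\Delta_bR+6c_5Q=0$ for each of these forms. The sphere is locally equivalent to $\bH$, so the same identity holds for every germ $e^u\th_\bH$. The first two rows of \eqref{table} force $c_4=c_5=0$.
\end{proof}

The heat kernel of $L$ with pole at the origin is given by the formula of Gaveau and Hulanicki \cite{Ga,Hu}:
\begin{equation}\label{kernel}
p_s=\frac1{2\pi}\int_\bR e^{i\tau t}k_s\,d\tau,\qquad
k_s=\frac{\tau e^{-\nu\tau s}}{4\pi\sinh\tau s}\,e^{-\rho\tau\coth\tau s}.
\end{equation}
Since $|\nu|<1$, the function $p_1$ is in the Schwartz class. Moreover
$$
p_s(z,t)=s^{-2}p_1(z/\sqrt s,t/s),\qquad p_s(z,-t)=\overline{p_s(z,t)}.
$$
For a quadratic form $u$ in $(\rho,t)$ define
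$$
\mu(s,s')=\int_\bH u\,p_s\,\overline{p_{s'}}\,dV,\qquad
m(u)=\int_0^1\mu(s,1-s)\,ds.
$$

We shall use the following elementary rule. If $f(s,s')$ is $C^1$ on the closed quadrant minus the origin and $f(0,s')=0$, then
\begin{equation}\label{rule}
\int_0^h(\pa_sf)(s,h-s)\,ds=\frac d{dh}\int_0^hf(s,h-s)\,ds.
\end{equation}
To see this, parametrize the segment by $s'$ and differentiate. The same rule holds for $\pa_{s'}$ if $f(s,0)=0$.

\begin{lem}\label{duhamel}
At the origin,
$$
\frac d{d\ep}\Big|_{\ep=0}a_2(e^{\ep u}\th_\bH)=-m(u).
$$
\end{lem}

\begin{proof}
For $s>0$ we have $\mu(s,s')=\big(e^{-s'L}(up_s)\big)(0)$, and $up_s$ is a Schwartz function vanishing at $0$. Hence $\mu$ is smooth up to the edge $s'=0$ and vanishes there. The edge $s=0$ is handled by conjugation. By scaling, $\mu$ is homogeneous of degree $0$.

Now cut off $u$ outside a small neighborhood of $0$ and pass to a compact quotient of $\bH$ by a lattice. This does not change $a_2$ at $0$. Since $u(0)=0$, Lemma \ref{cov} shows that $K_\ep(h,0,0)$ is the value at $(0,0)$ of the heat kernel of $e^{-\ep u/2}Le^{-\ep u/2}$. By Duhamel's formula, its derivative at $\ep=0$ is the value at $(0,0)$ of the kernel of
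$$
\frac12\int_0^he^{-(h-s)L}(uL+Lu)e^{-sL}\,ds.
$$
The heat kernel of the quotient is the sum of the lattice translates of $p_s$. Outside any neighborhood of $0$, the function $p_s$ and all its derivatives are $O(s^\infty)$, with rapid decay at infinity. Therefore the cutoff and the nontrivial translates contribute $O(h^\infty)$. We obtain
$$
\frac d{d\ep}\Big|_{\ep=0}K_\ep(h,0,0)
=-\frac12\int_0^h\big((\pa_s+\pa_{s'})\mu\big)(s,h-s)\,ds+O(h^\infty).
$$
By \eqref{rule} and homogeneity, the main term is $-\frac d{dh}\big(h\,m(u)\big)=-m(u)$. Comparison with \eqref{heat} proves the lemma.
\end{proof}

\subsection{Moments of the heat kernel}

\begin{lem}\label{moments}
One has
$$
m(\rho t)=0,\qquad m(\rho^2)-m(t^2)=16\alpha_\nu,\qquad 2m(t^2)-m(\rho^2)=24\beta_\nu.
$$
\end{lem}

\begin{proof}
For $u=\rho t$, the substitution $t\mapsto-t$ gives $\mu(s,s')=-\mu(s',s)$. Hence $m(\rho t)=0$.

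For the other two moments we apply Plancherel's theorem in $t$. Put
$$
h=s+s',\quad b=\tau\coth\tau s,\quad b'=\tau\coth\tau s',\quad
c=b+b'=\frac{\tau\sinh\tau h}{\sinh\tau s\,\sinh\tau s'},
$$
and $n(\tau)=e^{-\nu\tau}/\sinh\tau$. By \eqref{kernel},
\begin{equation}\label{gauss}
4\pi\int_0^\infty\rho^jk_sk_{s'}\,d\rho=\frac{j!\,N}{c^j},\qquad
N=\frac\tau{4\pi}\,n(\tau h).
\end{equation}
Take $j=2$ and $h=1$, and use
$$
\int_0^1\sinh^2\tau s\,\sinh^2\tau(1-s)\,ds=\frac14\Big(S^2+\frac32-\frac{3SC}{2\tau}\Big).
$$
The result is
\begin{equation}\label{mrho}
m(\rho^2)=\frac1{8\pi^2}\int_\bR n(\tau)
\Big(\frac1{2\tau}-\frac{3C}{4\tau^2S}+\frac3{4\tau S^2}\Big)d\tau.
\end{equation}

For $u=t^2$ we have $\mu=\frac1{2\pi}\int_\bR G\,d\tau$, where
$$
G=4\pi\int_0^\infty\pa_\tau k_s\,\pa_\tau k_{s'}\,d\rho.
$$
The quotient $k_s/\tau$ depends only on $\tau s$ and $\tau\rho$, so $\tau\pa_\tau k_s=\pa_s(sk_s)-b\rho k_s$. Thus \eqref{gauss} gives
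\begin{equation}\label{G}
\tau^2G=\pa_s\pa_{s'}(ss'N)-\pa_s\Big(\frac{sb'N}c\Big)
-\pa_{s'}\Big(\fr{s'bN}{c}\Big)+\frac{2bb'N}{c^2},
\end{equation}
where
$$
\frac{b'}c=1-\frac bc=\frac12\Big(1+\frac{\sinh\tau(s-s')}{\sinh\tau h}\Big).
$$
Along the segment $s+s'=h$ we find
$$
\int ss'\,ds=\frac{h^3}6,\qquad
\int\frac{sb'}c\,ds=\int\frac{s'b}c\,ds=\frac{J_1(\tau h)}{\tau^2},\qquad
\int\frac{bb'}{c^2}\,ds=\frac{J_2(\tau h)}\tau,
$$
with
$$
J_1(\tau)=\frac14\Big(\tau^2+\frac{\tau C}S-1\Big),\qquad
J_2(\tau)=\frac\tau4-\frac{SC-\tau}{8S^2}.
$$
The factor $N$ is constant on the segment. Integrating \eqref{G} by means of \eqref{rule} and setting $h=1$, we get
$$
m(t^2)=\frac1{8\pi^2}\int_\bR\frac1{\tau^2}
\Big(\frac16(\tau^3n)''-2(nJ_1)'+2nJ_2\Big)d\tau.
$$
The bracket vanishes to second order at $0$, because $G$ is smooth in $\tau$. So the integrand is holomorphic for $|\Im\tau|<\pi$, and it decays exponentially. We move the contour to $\Im\tau=1$ and integrate by parts. The integrand becomes $n\,(\tau^{-1}-4\tau^{-3}J_1+2\tau^{-2}J_2)$, that is,
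\begin{equation}\label{mt}
m(t^2)=\frac1{8\pi^2}\int_{\bR+i}n(\tau)
\Big(\frac1{2\tau}+\frac1{\tau^3}-\frac{5C}{4\tau^2S}+\frac1{4\tau S^2}\Big)d\tau.
\end{equation}

The bracket in \eqref{mrho} minus the bracket in \eqref{mt} equals $\varphi/(2\tau^3S^2)$. In view of \eqref{series}, the integrand of \eqref{mt} is therefore regular at $0$, and we may return to the real axis. Likewise, twice the bracket in \eqref{mt} minus the bracket in \eqref{mrho} equals $\psi/(4\tau^3S^2)$. Since $\varphi$ and $\psi$ are even, the remaining two identities follow from \eqref{const}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{a2thm}]
By \eqref{five}, \eqref{table} and Lemma \ref{duhamel},
$$
8c_1+4c_2=-m(\rho^2),\qquad 4c_1+4c_2=-m(t^2),\qquad 2c_3=m(\rho t).
$$
Lemma \ref{moments} gives $c_1=-4\alpha_\nu$, $c_2=-6\beta_\nu$ and $c_3=0$. The other two constants vanish by Lemma \ref{c45}.
\end{proof}

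\section{The Polyakov formula and extremal contact forms}
In this section $L_{\th,\nu}$ is assumed to be invertible.

\subsection{The Polyakov formula}

\begin{thm}\label{polyakov}
The number
$$
\calD_\nu(M)=\log\det L_{\th,\nu}-\alpha_\nu\int_MR^2dV-\beta_\nu\,\calI(\th)
$$
is independent of $\th$. Equivalently, for $\wh\th=e^u\th$,
\begin{equation}\label{pol2}
\begin{aligned}
\log\frac{\det L_{\wh\th,\nu}}{\det L_{\th,\nu}}
={}&4\alpha_\nu\Big(\int_M|\wh A|^2\wh{dV}-\int_M|A|^2dV\Big)\\
&+3(\alpha_\nu+\beta_\nu)\int_M(uPu+2Qu)\,dV.
\end{aligned}
\end{equation}
\end{thm}

\begin{proof}
By Proposition \ref{vardet} and Theorem \ref{a2thm}, the derivative of $\log\det L_{\th,\nu}$ in the direction $u$ is $\int u(4\alpha_\nu\Delta_bR+6\beta_\nu Q)\,dV$. By Lemma \ref{varlem} (i), this is also the derivative of $\alpha_\nu\int R^2dV+\beta_\nu\calI$. This proves the first assertion. For \eqref{pol2}, write $\int R^2dV=\calI+4\int|A|^2dV$ and apply Lemma \ref{varlem} (ii).
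\end{proof}

\subsection{Torsion-free forms and the sphere}

\begin{thm}\label{einstein}
Suppose that $\th_0$ has zero torsion and constant scalar curvature, of any sign. Then
$$
\det L_{\th,\nu}\ge\det L_{\th_0,\nu}
$$
for every contact form $\th$. Equality holds if and only if $\th$ also has zero torsion and constant scalar curvature.
\end{thm}

\begin{proof}
We have $Q_0=0$ and $P_0\ge0$. For $\th=e^u\th_0$, formula \eqref{pol2} reads
$$
\log\frac{\det L_{\th,\nu}}{\det L_{\th_0,\nu}}
=4\alpha_\nu\int_M|A|^2dV+3(\alpha_\nu+\beta_\nu)\int_MuP_0u\,dV_0,
$$
and both terms are nonnegative. If both vanish, then $A=0$ and $P_0u=0$. By \eqref{transQ} we get $\frac23\Delta_bR=Q=0$, so $R$ is constant. For the converse, exchange the roles of $\th$ and $\th_0$.
\end{proof}

\begin{thm}\label{sphere}
Let $\th_0$ be the standard contact form on the CR sphere $S^3$, and let $-1<\nu<1$. Then
$$
\det L_{\th,\nu}\ge\det L_{\th_0,\nu}
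$$
for every contact form $\th$. Equality holds if and only if $\th=c\,\Phi^*\th_0$ for a constant $c>0$ and a CR automorphism $\Phi$. For $\nu=0$ the minimum is $2^{1/24}$.
\end{thm}

\begin{proof}
By Jerison and Lee \cite{JL2}, the contact forms of constant scalar curvature on $S^3$ are exactly the forms $c\,\Phi^*\th_0$. All of these are torsion-free. So the first two assertions follow from Theorem \ref{einstein}.

Normalize $\th_0$ so that $R=2$. The spherical harmonics of bidegree $(p,q)$ form a space of dimension $p+q+1$, on which $L_{\th_0}$ acts by
$$
2pq+p+q+\tfrac12=\tfrac12(2p+1)(2q+1).
$$
Hence $\zeta_{\th_0}(\sigma)=2^\sigma\ell(\sigma)\ell(\sigma-1)$, where $\ell(\sigma)=(1-2^{-\sigma})\zeta(\sigma)$. We have $\ell(0)=0$, $\ell'(0)=-\frac12\log2$ and $\ell(-1)=\frac1{12}$. Therefore $-\zeta_{\th_0}'(0)=\frac1{24}\log2$.
\end{proof}

In particular, the spectrum of any one of the operators $L_{\th,\nu}$ singles out the standard forms among all contact forms on the CR sphere.

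\subsection{Embeddable manifolds}
Let $M$ be embeddable in some $\bC^N$. Takeuchi \cite{T} proved that $P\ge0$ and that $M$ has a contact form with $Q=0$. By Lemma \ref{varlem} (ii) and \eqref{transQ}, the functional $\calI$ therefore has a minimum $\calI(M)$, attained exactly at the forms with $Q=0$. Up to normalization, $\calI(M)$ is the total $Q$-prime curvature as generalized in \cite{T}.

Let $Y(M)$ be the CR Yamabe constant,
$$
Y(M)=\inf_\th\ \Big(\int_MdV\Big)^{-1/2}\int_MR\,dV.
$$
By \cite{JL1}, a minimizing form has constant $R$, and one exists if $Y(M)<Y(S^3)$.

\begin{thm}\label{embeddable}
If $M$ is embeddable, then every contact form satisfies
$$
\log\det L_{\th,\nu}\ge\calD_\nu(M)+\alpha_\nu Y(M)^2+\beta_\nu\,\calI(M).
$$
Equality holds if and only if $\th$ is a CR Yamabe minimizer with $Q=0$.
\end{thm}

\begin{proof}
By Theorem \ref{polyakov} and the positivity of $\alpha_\nu$ and $\beta_\nu$, it suffices to show that $\|R\|_{L^2}\ge|Y(M)|$, with equality exactly at the Yamabe minimizers. The argument is the same as in the Riemannian case. A minimizer gives equality, because its curvature is constant. If $Y(M)\ge0$, the remaining assertions follow from the Cauchy--Schwarz inequality.

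If $Y(M)<0$, let $v^2\th$ be a minimizer with $\|v\|_{L^4}=1$. By \eqref{trans},
$$
Y(M)=\int_M(8|v_1|^2+Rv^2)\,dV\ge8\int_M|v_1|^2dV-\|R\|_{L^2}.
$$
This gives the inequality. Equality forces $v$ to be constant, and then $\th$ is a minimizer.
\end{proof}

\section{Appendix: the constants for $\nu=0$}
Let $\eta=1/\sinh\tau$ and $I_k=\int_{\bR+i}\tau^{-k}\eta\,d\tau$. Summing the residues at $i\pi j$, $j\ge1$, gives
$$
I_1=-2\log2,\qquad I_3=\frac{3\zeta(3)}{2\pi^2}.
$$
Since $\eta'=-C/S^2$ and $\eta''=\eta+2\eta^3$, we have
$$
\begin{aligned}
\frac\varphi{\tau^3S^3}&=-\Big(\frac1{2\tau}+\frac2{\tau^3}\Big)\eta-\frac{\eta'}{\tau^2}+\frac{\eta''}{2\tau},\\
\frac\psi{\tau^3S^3}&=\Big(\frac5{2\tau}+\frac8{\tau^3}\Big)\eta+\frac{7\eta'}{\tau^2}-\frac{\eta''}{2\tau}.
\end{aligned}
$$
Shift the contour to $\bR+i$ and integrate by parts. The integrals of these two functions over $\bR$ are then seen to be $-\frac12I_1-3I_3$ and $\frac52I_1+21I_3$, respectively. Substitution in \eqref{const} shows that $\alpha_0$ and $\beta_0$ are the numbers in \eqref{intro-const}.

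\end{document}
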